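\documentclass[11pt]{amsart}
\usepackage[margin=1.3in]{geometry}
\usepackage{amsmath,amssymb,mathtools,enumerate,tikz}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{construction}{Construction}

\newcommand{\dfn}[1]{\emph{#1}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\A}{\mathrm{A}}
\newcommand{\B}{\mathrm{B}}
\newcommand{\Cw}{\mathrm{C}}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
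\DeclareMathOperator{\Tr}{Tr}

\title{Kuperberg's web basis is not positive}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Irreducible $\mathfrak{sl}_3$-webs give bases for the coordinate rings of the Grassmannians $\Gr(3,n)$ and of the $\SL_3$-character varieties of surfaces. They are the standard geometric candidate for the canonical bases predicted by Fock and Goncharov, and it has been an open problem whether their Laurent expansions in cluster coordinates are positive. We show that they are not, and that webs need not even be positive as functions. We exhibit an irreducible web whose invariant changes sign on the totally positive part of $\Gr(3,10)$. We deduce that almost all webs change sign, and that all but finitely many surfaces carry an irreducible web whose trace changes sign on higher Teichm\"uller space. The example comes from a honeycomb, which is also the web that Hopkins and Rubey attach to the Kreweras word $\A^r\B^r\Cw^r$. Its bump diagram turns the invariant into a product of $R$-matrices, and the negative sign comes from the Euler characteristic of a plane curve of degree $12$.
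\end{abstract}

\maketitle

\section{Introduction} \label{sec:intro}

A classical theorem of invariant theory says that noncrossing matchings give a basis for the $\SL_2$-invariants of a collection of vectors in the plane. The invariant of a matching is a product of $2\times 2$ minors, so it is positive whenever these minors are. The same happens on a punctured surface. There the basis consists of multicurves, and their traces are Laurent polynomials with positive coefficients in the square roots of the shear coordinates~\cite{FG06}.

In 1996, Kuperberg~\cite{Kup} found the $\SL_3$ counterpart of noncrossing matchings: the planar bipartite graphs called \dfn{irreducible} (or \dfn{non-elliptic}) \dfn{webs}. A web $\W$ with $n$ boundary vertices defines a polynomial $[\W]$ in the entries of a $3\times n$ matrix, and irreducible webs give a basis of the homogeneous coordinate ring of $\Gr(3,n)$~\cite{Kup,FP}. Call a real $3\times n$ matrix \dfn{positive} if all its minors $\Delta_{ijk}$, $i<j<k$, are positive. It is no longer clear from the definition what sign $[\W]$ has on such matrices.

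\begin{example} \label{ex:intro}
The smallest web invariants which are not products of minors have six boundary vertices. One of them is
\[ \Delta_{146}\Delta_{235}-\Delta_{156}\Delta_{234}. \]
In spite of the minus sign, it is positive on all positive matrices, because it is a cluster variable in Scott's cluster structure~\cite{Scott}.
\end{example}

Our first result says that this example is misleading.

\begin{thm} \label{thm:main}
For every $n\geq 10$ there is an irreducible web $\W$ with $n$ boundary vertices such that $[\W]$ takes both positive and negative values on positive $3\times n$ matrices. In particular, the Laurent expansion of $[\W]$ has coefficients of both signs in every cluster of $\Gr(3,n)$.
\end{thm}

The positivity of webs matters most on surfaces. The duality conjecture of Fock and Goncharov~\cite{FG06} asks for a canonical basis of functions on the moduli space of framed $\PGL_3$-local systems on a punctured surface. The basis should be indexed by tropical points, and its elements should be positive Laurent polynomials in the coordinates of every ideal triangulation. Theta functions~\cite{GHKK} provide such a basis in great generality, but they are hard to compute, and the explicit candidate has been the basis of web traces. Douglas and Sun~\cite{DS} matched irreducible webs with tropical points. Kim~\cite{Kim} then built a duality map out of webs and proved that its image is a basis, leaving Laurent positivity open for webs with trivalent vertices. On unpunctured marked surfaces, Ishibashi and Yuasa~\cite{IY} proved Laurent positivity for the webs they call elevation-preserving.

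We answer the positivity question in the negative. By the \dfn{higher Teichm\"uller space} of a surface we mean the locus where all Fock--Goncharov coordinates for $\PGL_3$ are positive if the surface has punctures, and the Hitchin component if it is closed.

\begin{thm} \label{thm:surface}
Let $\Sigma$ be an oriented surface of genus $g$ with $p\geq 0$ punctures, where $g+p\geq 10$. Then there is a connected irreducible web on $\Sigma$ whose trace takes both positive and negative values on the higher Teichm\"uller space of $\Sigma$. In particular, if $p\geq 1$, its Laurent expansion has coefficients of both signs in every cluster chart.
\end{thm}

So positivity cannot be restored by changing sign conventions or by choosing a better chart. Nor does it help to replace parallel loops by bracelets, since our web is connected and is not a loop.

The webs we construct are large. But their behavior is the typical one:

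\begin{thm} \label{thm:most}
Consider the irreducible webs with $3n$ boundary vertices, each of degree one. The proportion of them whose invariant does not change sign on positive matrices tends to $0$ exponentially fast in $n$.
\end{thm}

Two other defects of the web basis were already known. Khovanov and Kuperberg~\cite{KK} showed that it differs from the dual canonical basis (see~\cite{GLTV} for a recent comparison of the two), and its structure constants can be negative~\cite{FP} (see also~\cite{CHW}). Neither fact implies our results. Indeed, for $\SL_2$ the multicurve basis can have negative structure constants~\cite{Thu}, although it is Laurent positive.

The honeycomb web behind our example can be drawn using the description of webs in Hopkins and Rubey's work on Kreweras words~\cite{HR}, which is related to an earlier one of Tymoczko~\cite{Tym}. They obtain a web by superimposing two noncrossing matchings and breaking apart the crossings, and they use this to follow trips through the web. We use it to compute the invariant. Each broken crossing is Yang's $R$-matrix at a special value, so the Yang--Baxter equation can be applied along the arcs. For the word $\A^r\B^r\Cw^r$ this identifies certain values of the invariant with Euler characteristics of spaces of subspaces, in given position relative to three general flags in $\CC^r$. In the language of puzzles, this identification is a theorem of Knutson and Zinn-Justin~\cite{KZJ}.

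Derksen, Weyman, and Zelevinsky~\cite[Example~3.6]{DWZ} observed that a general quiver representation can have a quiver Grassmannian which is a curve of negative Euler characteristic; see also~\cite{LW}. Their example suggested ours. The new step is to find a degeneration of positive matrices which isolates such a curve inside a web invariant, with genus so large that it outweighs all the remaining terms.

In Section~\ref{sec:webs} we recall webs and bump diagrams. In Section~\ref{sec:flags} we derive the Euler characteristic formula. Section~\ref{sec:sign} contains the proofs of Theorems~\ref{thm:main} and~\ref{thm:most}, and Section~\ref{sec:surfaces} that of Theorem~\ref{thm:surface}. Section~\ref{sec:future} lists some questions which remain.

\section{Webs and bump diagrams} \label{sec:webs}

In this section we fix conventions and write down the invariant that we will study. Let $V=\CC^3$, with basis $e_1,e_2,e_3$, and set $e_4\coloneqq e_1$. We write $[r]\coloneqq\{1,\ldots,r\}$.

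\begin{definition}
A \dfn{web} is a bipartite graph embedded in a disk, with white boundary vertices $1,\ldots,n$ in counterclockwise order, all of whose internal vertices are trivalent. As in~\cite{FP}, boundary vertices may have any degree, including zero. A web is \dfn{irreducible} if it has no multiple edges and no $4$-cycle of internal vertices.

The \dfn{invariant} $[\W](x_1,\ldots,x_n)$ is defined as follows. Put the form $\det$ at each black vertex, the dual tensor $\sum_{\pi}\operatorname{sgn}(\pi)\,e_{\pi(1)}\otimes e_{\pi(2)}\otimes e_{\pi(3)}$ at each internal white vertex, and a copy of $x_i\in V$ on each edge at boundary vertex $i$. Then contract along the edges.
\end{definition}

This requires an ordering of the edges at each vertex. The choice only affects the overall sign of $[\W]$, which plays no role in our theorems.

A \dfn{Kreweras word} has equally many letters $\A$, $\B$, and $\Cw$, and none of its prefixes has more $\B$'s than $\A$'s or more $\Cw$'s than $\A$'s. Its \dfn{bump diagram} consists of the noncrossing matching of the $\A$'s with the $\B$'s, drawn in blue, and that of the $\A$'s with the $\Cw$'s, drawn in crimson.

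\begin{construction}[Hopkins--Rubey~\cite{HR}] \label{con:break}
Replace each crossing of two arcs by an edge. One endpoint is black and receives the two strands that come from the right ends of the arcs. The other is white and receives the two strands that come from the left ends. At each letter $\A$, attach the two arcs to a new black vertex, and join this vertex to the boundary. The result is an irreducible web.
\end{construction}

We only need the word $\A^r\B^r\Cw^r$. Its $i$th blue arc is $(i,2r+1-i)$ and its $j$th crimson arc is $(j,3r+1-j)$. These cross away from their endpoints exactly when $i<j$. The resulting web is the \dfn{honeycomb} $\Hc_r$, a triangular piece of the hexagonal lattice with $r$ boundary vertices on each side; see Figure~\ref{fig:honeycomb}.

\begin{figure}
\begin{center}
\begin{tikzpicture}[scale=0.62]
\foreach \i in {1,...,9} {\node[below] at (\i,0) {\small \i};}
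\foreach \i in {1,2,3} {
\draw[very thick,blue] (\i,0) arc (180:0:{3.5-\i});
\draw[very thick,red,dashed] (\i,0) arc (180:0:{5-\i});}
\end{tikzpicture}
\qquad\qquad
\begin{tikzpicture}[scale=0.55]
\foreach \p/\q in {0/0,1.732/0,3.464/0,0.866/1.5,2.598/1.5,1.732/3} {
\foreach \a in {30,150,270} {\draw[thick] (\p,\q) -- ++(\a:1);}}
\foreach \p/\q in {0/0,1.732/0,3.464/0,0.866/1.5,2.598/1.5,1.732/3} {
\fill (\p,\q) circle (4pt);
\foreach \a in {30,150,270} {\draw[fill=white] (\p,\q) ++(\a:1) circle (4pt);}}
\foreach \l/\p/\q in {1/0/-1.55,2/1.732/-1.55,3/3.464/-1.55,4/4.8/0.75,5/3.9/2.25,6/3.05/3.75,7/0.4/3.75,8/-0.45/2.25,9/-1.3/0.75} {\node at (\p,\q) {\small \l};}
\end{tikzpicture}
\end{center}
\caption{The bump diagram of $\A^3\B^3\Cw^3$ and the honeycomb $\Hc_3$.} \label{fig:honeycomb}
\end{figure}

It is convenient to index the boundary vectors by the arcs:
\begin{equation} \label{eq:abc}
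a_i\coloneqq x_i,\qquad b_i\coloneqq x_{2r+1-i},\qquad c_i\coloneqq x_{3r+1-i}\qquad (i\in[r]).
\end{equation}
Put $a=a_1\otimes\cdots\otimes a_r$, and similarly for $b$ and $c$. Let $P_{ij}$ be the operator on $V^{\otimes r}\otimes V^{\otimes r}$ which exchanges the $i$th factor of the first group with the $j$th factor of the second. For variables $z=(z_1,\ldots,z_r)$ define
\[ R_{ij}(z)\coloneqq 1-\frac{P_{ij}}{1+z_j-z_i},\qquad K(z)\coloneqq\prod_{i<j}R_{ij}(z). \]
In the product, $R_{ij}$ is applied before $R_{i'j'}$ whenever $i\leq i'$ and $j\geq j'$. Any two factors not compared by this rule commute. Finally, let $D_a$ be the linear form with $D_a(b\otimes c)=\prod_i\det(a_i,b_i,c_i)$, and set
\[ \Phi_z(a,b,c)\coloneqq D_a\bigl(K(z)(b\otimes c)\bigr). \]
We extend $\Phi_z$ to a trilinear form on $V^{\otimes r}$.

\begin{prop} \label{prop:product}
We have $[\Hc_r]=\pm\Phi_0$.
\end{prop}
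\begin{proof}
Follow the arcs from right to left. Blue arc $i$ meets the crimson arcs $r,r-1,\ldots,i+1$ in this order, and crimson arc $j$ meets the blue arcs $1,2,\ldots,j-1$ in this order. At a broken crossing, two vectors $v,v'$ enter the black vertex and $\pm(v\otimes v'-v'\otimes v)$ leaves the white one. This is $\pm R_{ij}(0)$. At the end, the two arcs numbered $i$ meet $a_i$ at a black vertex.
\end{proof}

From now on we choose the sign so that $[\Hc_r]=\Phi_0$.

\begin{example} \label{ex:two}
For $r=2$ we have $\Phi_z=D-D'/(1+z_2-z_1)$, where
\[ D=\det(a_1,b_1,c_1)\det(a_2,b_2,c_2),\qquad D'=\det(a_1,c_2,c_1)\det(a_2,b_2,b_1). \]
So $[\Hc_2]=D-D'$ is the invariant of Example~\ref{ex:intro}.
\end{example}

\section{Honeycombs and triples of flags} \label{sec:flags}

In this section we evaluate $[\Hc_r]$ on vectors which lie along the sides of a triangle. Given numbers $t_{\sigma,j}$ for $\sigma\in[3]$ and $j\in[r]$, let $x(t)$ be the $3\times 3r$ matrix with columns
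\begin{equation} \label{eq:xt}
x_{\sigma r+1-j}\coloneqq e_\sigma+t_{\sigma,j}\,e_{\sigma+1}.
\end{equation}

For a complete flag $F$ in $\CC^r$ and a subspace $U$, the \dfn{jump set} of $U$ is
\[ J_F(U)\coloneqq\{j\in[r]\colon U\cap F_j\neq U\cap F_{j-1}\}. \]
The subspaces with jump set $\lambda$ form the Schubert cell $X_\lambda(F)$. We write $\chi$ for the compactly supported Euler characteristic, which is additive over stratifications. For a constructible function $f$ we put $\int f\,d\chi\coloneqq\sum_{y} y\,\chi(f^{-1}(y))$.

\begin{thm}[cf.\ Knutson--Zinn-Justin~\cite{KZJ}] \label{thm:euler}
Let $F^1,F^2,F^3$ be general complete flags in $\CC^r$. Then
\[ [\Hc_r](x(t))=\int\ \prod_{\sigma=1}^{3}\ \prod_{j\in J_{F^\sigma}(U)}t_{\sigma,j}\ \,d\chi(U), \]
where the integral is over all subspaces $U\subseteq\CC^r$, of all dimensions.
\end{thm}

This is the puzzle formula of~\cite{KZJ} for the Euler characteristic of an intersection of three Schubert cells, restated for webs. Our application depends on the signs and on the direction in which each side is read. So we give a proof, which follows the strategy of~\cite{KZJ} and is short in terms of the bump diagram. First, an example.

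\begin{example} \label{ex:euler}
Let $r=2$. Three general flags are three points of $\PP^1$. Their complement has Euler characteristic $-1$, so the theorem says that $t_{1,2}t_{2,2}t_{3,2}$ has coefficient $-1$. This coefficient is the value of $[\Hc_2]$ at $a=e_2\otimes e_1$, $b=e_2\otimes e_3$, $c=e_3\otimes e_1$. In Example~\ref{ex:two} we indeed get $D=0$ and $D'=1$.
\end{example}

We need two lemmas about $\Phi_z$. Let $s_i$ be the transposition of $i$ and $i+1$. It acts on the variables $z$, on subsets of $[r]$, and on $V^{\otimes r}$. Define an operator on $V^{\otimes r}$ by
\[ \check R_i\coloneqq\frac{1+u\,s_i}{1+u},\qquad\text{where } u=z_{i+1}-z_i. \]
In this formula $s_i$ only permutes the tensor factors.

\begin{lemma} \label{lem:exchange}
For all $a,b,c\in V^{\otimes r}$ we have $\Phi_z(\check R_i a,b,c)=\Phi_{s_iz}(a,\check R_ib,\check R_ic)$.
\end{lemma}
\begin{proof}
Suppose first that $r=2$. Let $\pi_a,\pi_b,\pi_c$ act on multilinear forms by exchanging the two $a$'s, $b$'s, and $c$'s respectively. In the notation of Example~\ref{ex:two},
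\[ \pi_b\pi_cD=\pi_aD,\qquad \pi_bD'=\pi_cD'=-D',\qquad (1-\pi_b)(1-\pi_c)D=(1+\pi_a)D'. \]
The first two identities are clear. Both sides of the third are symmetric in $a_1,a_2$, and for $a_1=a_2$ it is the three-term Pl\"ucker relation in $V/\CC a_1$. It can be rewritten as $(\pi_b+\pi_c)D=(1+\pi_a)(D-D')$. Hence
\begin{align*}
(1+u\pi_b)(1+u\pi_c)\Bigl(D-\frac{D'}{1-u}\Bigr)
&=(1+u)(1+u\pi_a)D-u(1+\pi_a)D'-(1-u)D'\\
&=(1+u)(1+u\pi_a)\Bigl(D-\frac{D'}{1+u}\Bigr).
\end{align*}
Dividing by $(1+u)^2$ gives the claim.

For general $r$ we use the Yang--Baxter equation. If $p_{kl}$ exchanges factors $k$ and $l$ of $V^{\otimes 3}$, it reads
\begin{equation} \label{eq:ybe}
\Bigl(1+\frac{p_{23}}{w}\Bigr)\Bigl(1+\frac{p_{13}}{w+u}\Bigr)(1+up_{12})
=(1+up_{12})\Bigl(1+\frac{p_{23}}{w+u}\Bigr)\Bigl(1+\frac{p_{13}}{w}\Bigr).
\end{equation}
Order the factors of $K$ so that $R_{i,i+1}$ is applied last, and so that each of the pairs $R_{i+1,j}R_{i,j}$ for $j\geq i+2$ and $R_{h,i}R_{h,i+1}$ for $h<i$ is consecutive. No other factor involves the four arcs numbered $i$ or $i+1$.

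By~\eqref{eq:ybe} with $w=z_i-z_j-1$, the operator $\check R_i$ on the blue arcs passes through a pair of the first kind, changing its parameters from $s_iz$ to $z$. By~\eqref{eq:ybe} with $w=z_h-z_{i+1}-1$, the operator $\check R_i$ on the crimson arcs does the same to a pair of the second kind. After these moves the two operators stand directly before $R_{i,i+1}(s_iz)$ and the determinants numbered $i$ and $i+1$. The case $r=2$ finishes the proof.
\end{proof}

For $\lambda\subseteq[r]$ and $\sigma\in[3]$, let $|\lambda\rangle_\sigma\in V^{\otimes r}$ be the tensor whose $i$th factor is $e_{\sigma+1}$ if $i\in\lambda$ and $e_\sigma$ otherwise. Put
\[ N^\lambda_{\mu\nu}(z)\coloneqq\Phi_z\bigl(|\lambda\rangle_1,|\mu\rangle_2,|\nu\rangle_3\bigr). \]
Since $\Phi_z$ is $\SL_3$-invariant, this vanishes unless each of $e_1,e_2,e_3$ is used $r$ times, that is, unless $\lambda,\mu,\nu$ have the same size. Fix this size $k$, and let $\omega\coloneqq\{r-k+1,\ldots,r\}$.

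\begin{lemma} \label{lem:base}
We have $N^\omega_{\mu\nu}(z)=1$ if $\mu=\nu=\omega$, and $N^\omega_{\mu\nu}(z)=0$ otherwise.
\end{lemma}
\begin{proof}
Let $a=|\omega\rangle_1$, $b=|\mu\rangle_2$, and $c=|\nu\rangle_3$. The value claimed is $D_a(b\otimes c)$. So it suffices to show, by induction on $r$, that $K(z)$ may be replaced by $1$.

Suppose $a_1=e_1$. Crimson arc $1$ has no crossings, and $c_1\in\{e_3,e_1\}$. So $\det(a_1,v,c_1)$ vanishes unless $v$ has a nonzero $e_2$-coordinate. We may apply the factors $R_{1j}$ before all others. Any term of their product which contains some $P_{1j}$ leaves one of the vectors $c_j$ on blue arc $1$, and therefore contributes zero. What remains is $\det(a_1,b_1,c_1)$ times an expression of the same form for the arcs $2,\ldots,r$.

Otherwise $a_r=e_2$. Blue arc $r$ has no crossings, and $\det(a_r,b_r,v)$ vanishes unless $v$ has a nonzero $e_1$-coordinate, which none of the $b_i$ has. So we may apply the factors $R_{ir}$ first and remove them in the same way.
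\end{proof}

Next we recall three facts about Chern--Schwartz--MacPherson classes on the Grassmannian $X=\Gr(k,r)$.

\begin{enumerate}
\item[(C1)] Every constructible set $Y\subseteq X$ has a class $c(Y)\in H^*(X)$. It is additive in $Y$, it satisfies $\int_Xc(Y)=\chi(Y)$, and $c(X)$ is the total Chern class of the tangent bundle~\cite{Mac}.
\item[(C2)] Put $S(Y)\coloneqq c(Y)/c(X)$. Then $S(Y\cap gY')=S(Y)S(Y')$ for general $g\in\GL_r$. This is Sch\"urmann's theorem~\cite{Sch} combined with Kleiman transversality.
\item[(C3)] Let the diagonal torus act on $\CC^r$ with weights $z_1,\ldots,z_r$. The classes $S_\lambda$ of the Schubert cells of the standard flag lift to completed equivariant cohomology~\cite{Ohm}. Write $S_\lambda|_I(z)$ for the restriction to the coordinate subspace indexed by $I$. Then $S_\lambda|_\omega=\delta_{\lambda,\omega}$, and with $u=z_{i+1}-z_i$,
\begin{equation} \label{eq:left}
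S_\lambda|_{s_iI}(z)=\frac{S_\lambda|_I(s_iz)+u\,S_{s_i\lambda}|_I(s_iz)}{1+u}.
\end{equation}
\end{enumerate}
The first formula in (C3) holds because $X_\omega$ is the open cell. The second is the left Demazure--Lusztig recursion~\cite{RV,MNS}. As a check on conventions, $X_{\{1\}}\subset\PP^1$ is a point with tangent weight $u=z_2-z_1$, and~\eqref{eq:left} correctly gives $S_{\{1\}}|_{\{1\}}=u/(1+u)$.

\begin{proof}[Proof of Theorem~\ref{thm:euler}]
For each $\sigma$, identify the span of the tensors $|\lambda\rangle_\sigma$ with a single space having orthonormal basis $|\lambda\rangle$. The operators $\check R_i$ preserve this space and are symmetric. Put $\psi_I(z)\coloneqq\sum_\lambda S_\lambda|_I(z)\,|\lambda\rangle$. Then (C3) says that $\psi_\omega=|\omega\rangle$ and $\psi_{s_iI}(z)=\check R_i\psi_I(s_iz)$. We claim that for all $b,c$ in this space,
\[ \Phi_z(\psi_I(z),b,c)=\langle\psi_I(z),b\rangle\,\langle\psi_I(z),c\rangle. \]
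For $I=\omega$ this is Lemma~\ref{lem:base}. If it holds for $I$, then Lemma~\ref{lem:exchange} gives
\[ \Phi_z(\psi_{s_iI}(z),b,c)=\Phi_{s_iz}(\psi_I(s_iz),\check R_ib,\check R_ic)=\langle\psi_{s_iI}(z),b\rangle\,\langle\psi_{s_iI}(z),c\rangle. \]
So it holds for all $I$. Equivariant classes on $X$ are determined by their restrictions to the fixed points, so $S_\mu S_\nu=\sum_\lambda N^\lambda_{\mu\nu}(z)S_\lambda$. We now set $z=0$, which returns us to ordinary cohomology.

Let $\lambda^*\coloneqq\{r+1-j\colon j\in\lambda\}$. Two general flags are opposite, so $X_\lambda(F^1)\cap X_\kappa(F^2)$ is stable under a maximal torus. It contains one fixed point if $\kappa=\lambda^*$ and none otherwise. Its Euler characteristic is the number of fixed points, so (C1) and (C2) give $\int_Xc(X)S_\lambda S_\kappa=\delta_{\kappa,\lambda^*}$. Therefore
\[ \chi\bigl(X_\lambda(F^1)\cap X_\mu(F^2)\cap X_\nu(F^3)\bigr)=\int_Xc(X)S_\lambda S_\mu S_\nu=N^{\lambda^*}_{\mu\nu}(0). \]
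By~\eqref{eq:abc}, \eqref{eq:xt}, and Proposition~\ref{prop:product}, the right side is the coefficient of the monomial $\prod_{j\in\lambda}t_{1,j}\prod_{j\in\mu}t_{2,j}\prod_{j\in\nu}t_{3,j}$ in $[\Hc_r](x(t))$.
\end{proof}

\section{The change of sign} \label{sec:sign}

In this section we prove Theorems~\ref{thm:main} and~\ref{thm:most}.

The columns of $x(t)$ go around the triangle in order when
\begin{equation} \label{eq:monotone}
t_{\sigma,1}\geq t_{\sigma,2}\geq\cdots\geq t_{\sigma,r}>0\qquad\text{for each }\sigma.
\end{equation}
Under this condition, subspaces in special position weigh at least as much as general ones. So the $-1$ of Example~\ref{ex:euler}, which comes from an open stratum, does no harm. We need a closed stratum with negative Euler characteristic, and weights which suppress nearly everything else.

From now on $r=102$. For $T>\tau>1$, let $x(T,\tau)$ be the matrix $x(t)$ with
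\begin{equation} \label{eq:weights}
t_{\sigma,j}\coloneqq\begin{cases}
T^{23} & \text{if } 1\leq j\leq 33;\\
T & \text{if } 34\leq j\leq 66;\\
\tau\,T^{-22} & \text{if } \sigma=3 \text{ and } 67\leq j\leq 78;\\
T^{-22} & \text{otherwise.}
\end{cases}
\end{equation}
These weights satisfy~\eqref{eq:monotone}. The main computation of the paper is the following.

\begin{lemma} \label{lem:key}
For every $\tau>1$,
\[ \lim_{T\to\infty}\,[\Hc_{102}](x(T,\tau))=\tau^{12}-108(\tau-1)+7. \]
\end{lemma}

\begin{example} \label{ex:values}
At $\tau=2$ the limit is $3995$. At $\tau=7/6$ it is $(7/6)^{12}-11$, which is negative because $(7/6)^{12}<e^2<8$.
\end{example}

The exponents in~\eqref{eq:weights} are explained by the next lemma. They form Schofield's canonical stability weight~\cite{Scho} for a representation of a quiver of type $\widetilde E_6$.

\begin{lemma} \label{lem:rigid}
There is a vector space $E$ of dimension $34$, with subspaces $E^\sigma_1\subset E^\sigma_2$ of dimensions $11$ and $22$ for each $\sigma\in[3]$, which has the following properties.
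\begin{enumerate}[(a)]
\item A general triple of partial flags of dimensions $(33,66)$ in $\CC^{102}$ is isomorphic to the triple $E^\sigma_1\otimes\CC^3\subset E^\sigma_2\otimes\CC^3$ in $E\otimes\CC^3$.
\item For a subspace $U\subseteq E\otimes\CC^3$, put
\[ \theta(U)\coloneqq\sum_{\sigma=1}^3\Bigl(22\dim\bigl(U\cap(E^\sigma_1\otimes\CC^3)\bigr)+23\dim\bigl(U\cap(E^\sigma_2\otimes\CC^3)\bigr)-22\dim U\Bigr). \]
Then $\theta(U)\leq 0$, with equality exactly when $U=E\otimes L$ for a subspace $L\subseteq\CC^3$.
\end{enumerate}
\end{lemma}
\begin{proof}
Consider the quiver with arrows $(\sigma,1)\to(\sigma,2)\to 0$ for $\sigma\in[3]$. For representations $M,N$ with dimension vectors $m,n$, its Euler form is
\[ \langle M,N\rangle=\dim\Hom(M,N)-\dim\Ext^1(M,N)=\sum_im_in_i-\sum_{i\to j}m_in_j. \]
The quiver has type $\widetilde E_6$, and its minimal imaginary root $\delta$ has entries $1,2,3$ along each arm. Let $\varepsilon$ be the simple root at $0$. Then $11\delta+\varepsilon$ has entries $11,22,34$ along each arm. It is a real root, and its defect $\langle\delta,11\delta+\varepsilon\rangle=-3$ is nonzero. For an extended Dynkin quiver, every positive real root of nonzero defect is the dimension vector of a representation $M$ with $\End(M)=\CC$ and $\Ext^1(M,M)=0$~\cite{DR}. Fix this $M$, and let $E$ be its space at the vertex $0$.

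For any representation $N$ define
\[ \theta(N)\coloneqq\langle M,N\rangle-\langle N,M\rangle=\sum_{\sigma=1}^3\bigl(22\,n_{(\sigma,1)}+23\,n_{(\sigma,2)}-22\,n_0\bigr). \]
Let $0\neq N\subsetneq M$ be a subrepresentation. Since path algebras are hereditary, $\Ext^1(N,M/N)$ is a quotient of $\Ext^1(M,M)=0$. Since $\End(M)=\CC$, we have $\Hom(M/N,N)=0$ and $\Ext^1(M/N,N)\neq 0$. Thus
\begin{equation} \label{eq:stable}
\theta(N)=\langle M/N,N\rangle-\langle N,M/N\rangle<0.
\end{equation}
In particular all the maps in $M$ are injective, since a kernel would give a subrepresentation with $\theta>0$. Their images in $E$ are our subspaces $E^\sigma_1\subset E^\sigma_2$.

The representation $M\otimes\CC^3$ has no self-extensions, so its orbit is open in the space of representations of its dimension vector. This proves (a).

For (b), intersect $U$ with the partial flags to get a subrepresentation $N$ of $M\otimes\CC^3$ with $\theta(N)=\theta(U)$. The filtration $M\subset M^{\oplus2}\subset M^{\oplus3}$ induces a filtration of $N$ whose three quotients embed in $M$. By~\eqref{eq:stable} we get $\theta(N)\leq 0$, with equality only if each quotient is $0$ or $M$. In that case $N$ is a direct sum of copies of $M$, because $\Ext^1(M,M)=0$. Then $N=M\otimes L$ for some $L$, because $\End(M)=\CC$. Conversely, $\theta(M\otimes L)=0$.
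\end{proof}

The next lemma produces the curve.

\begin{lemma} \label{lem:curve}
Let $Y$ be a general $12$-dimensional subspace of $\CC^{12}\otimes\CC^3$. Then
\[ \int\tau^{\dim(Y\cap(\CC^{12}\otimes L))}\,d\chi(L)=\tau^{12}-108(\tau-1)+7, \]
where the integral is over all subspaces $L\subseteq\CC^3$.
\end{lemma}
\begin{proof}
The subspaces $L=0$ and $L=\CC^3$ contribute $1$ and $\tau^{12}$.

The tensors of rank one form a $13$-dimensional subvariety of $\PP^{35}$, and a general $\PP^{11}$ misses it. So the intersection is zero whenever $\dim L=1$, and these subspaces contribute $\chi(\PP^2)=3$.

If $L$ is the kernel of a linear form $\varphi\neq0$, then $Y\cap(\CC^{12}\otimes L)$ is the kernel of $1\otimes\varphi\colon Y\to\CC^{12}$. As $\varphi$ varies, these maps sweep out a general plane in the projective space of $12\times12$ matrices. The matrices of corank at least two have codimension $4$, and the hypersurface $\det=0$ is smooth away from them. So by Bertini's theorem the kernel has dimension one along a smooth plane curve $Z$ of degree $12$, and is zero elsewhere. This curve has genus $55$, so $\chi(Z)=-108$. The subspaces of dimension two therefore contribute $3-108(\tau-1)$.
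\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:key}]
Theorem~\ref{thm:euler} holds for a dense open $\GL_{102}$-invariant set of triples of flags. By Lemma~\ref{lem:rigid}(a), this set contains a dense open subset of the irreducible variety of triples in $E\otimes\CC^3$ with
\[ F^\sigma_{33}=E^\sigma_1\otimes\CC^3,\qquad F^\sigma_{66}=E^\sigma_2\otimes\CC^3\qquad(\sigma\in[3]). \]
So we may use such a triple, and we may assume that
\[ Y\coloneqq F^3_{78}/F^3_{66}\ \subset\ (E/E^3_2)\otimes\CC^3\cong\CC^{12}\otimes\CC^3 \]
is a general subspace of dimension $12$.

The set $J_F(U)$ has $\dim(U\cap F_j)$ elements in $[j]$. So with the weights~\eqref{eq:weights}, the integrand in Theorem~\ref{thm:euler} is
\[ T^{\theta(U)}\,\tau^{\rho(U)},\qquad\text{where }\rho(U)\coloneqq\dim(U\cap F^3_{78})-\dim(U\cap F^3_{66}). \]
The integral is a finite sum over the level sets of $(\theta,\rho)$. By Lemma~\ref{lem:rigid}(b), only the subspaces $U=E\otimes L$ contribute to its limit as $T\to\infty$. For these, $\rho(U)=\dim(Y\cap(\CC^{12}\otimes L))$. The map $L\mapsto E\otimes L$ is a closed embedding, so the limit is the integral of Lemma~\ref{lem:curve}.
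\end{proof}

The matrix $x(T,\tau)$ has only ten distinct columns. From left to right, they occur with multiplicities
\begin{equation} \label{eq:degrees}
(d_1,\ldots,d_{10})=(36,33,33,\ 36,33,33,\ 24,12,33,33).
\end{equation}

\begin{definition} \label{def:W}
Let $\W_0$ be the web with ten boundary vertices obtained from $\Hc_{102}$ by merging consecutive boundary vertices in blocks of sizes $d_1,\ldots,d_{10}$.
\end{definition}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Two boundary vertices of $\Hc_{102}$ have a common neighbor only at the three corners, and each block lies within one side. So $\W_0$ has no multiple edges. Its internal vertices lie in the hexagonal lattice, so it is irreducible.

The value of $[\W_0]$ on the ten distinct columns of $x(T,\tau)$ is $[\Hc_{102}](x(T,\tau))$. By Lemma~\ref{lem:key} and Example~\ref{ex:values}, for large $T$ this is positive when $\tau=2$ and negative when $\tau=7/6$.

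After positive rescaling, the ten columns lie in order on the boundary of the triangle with vertices $e_1,e_2,e_3$. An arbitrarily small perturbation makes them the vertices of a strictly convex polygon, and then they form a positive matrix. By continuity, $[\W_0]$ takes both signs on positive matrices.

For $n>10$ we add isolated boundary vertices. This suffices because every positive matrix extends to one with more columns. Finally, all cluster variables are positive on positive matrices~\cite{Scott}. So a Laurent expansion with coefficients of one sign is impossible.
\end{proof}

The same perturbation, applied to all $306$ columns, shows that $[\Hc_{102}]$ itself changes sign on positive matrices.

\begin{proof}[Proof of Theorem~\ref{thm:most}]
The webs in question are in bijection with the lattice words of standard Young tableaux of shape $3\times n$~\cite{KK}. There are $2\,(3n)!/(n!\,(n+1)!\,(n+2)!)$ of these, which is at least a constant times $27^n/n^4$.

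In Tymoczko's form of the bijection~\cite{Tym}, one draws the noncrossing matching of the $1$'s with the $2$'s and that of the $2$'s with the $3$'s, and breaks apart the crossings. A consecutive subword $1^r2^r3^r$ is matched within itself. Its arcs are those of the bump diagram of $\A^r\B^r\Cw^r$, turned by a third of a revolution, so it yields a component $\Hc_r$. By cutting a word into blocks of length $3r$, we see that at most $27^n(1-27^{-r})^{\lfloor n/r\rfloor}$ words avoid this subword. Hence all but an exponentially small proportion of the webs have a component $\Hc_{102}$ on consecutive boundary vertices.

For such a web, $[\W]=f(x')h(x'')$. Here $f=[\Hc_{102}]$, and $h$ is a nonzero polynomial in the remaining columns $x''$. Suppose $[\W]$ does not change sign on positive matrices. Any positive matrix $x'$ can be completed to a positive matrix by some $x''$ with $h(x'')\neq0$. Keeping $x''$ fixed, we see that $f\geq0$ near $x'$ or $f\leq0$ near $x'$. These two conditions on $x'$ are open, and they exclude each other because $f$ is a nonzero polynomial. The set of positive matrices is connected, so $f$ does not change sign. This is a contradiction.
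\end{proof}

\section{Surfaces} \label{sec:surfaces}

In this section we carry the example over to surfaces by doubling it.

A web on a surface has no boundary vertices. It is \dfn{irreducible} if none of its faces is a disk with fewer than six sides. Given an $\SL_3$-local system, its \dfn{trace} is defined by the same contraction as before, using parallel transport along the edges. Since $\PGL_3(\RR)=\SL_3(\RR)$, the trace is a function on higher Teichm\"uller space.

We recall the coordinates of Fock and Goncharov~\cite{FG06,FG07}. A flag in $\RR^3$ is given by a vector $v$ and a covector $\alpha$ with $\alpha(v)=0$, both up to scale. A framed local system has a flag at each vertex of an ideal triangulation. A triangle with flags $(v_i,\alpha_i)$, $i\in[3]$, has the coordinate
\begin{equation} \label{eq:triple}
\frac{\alpha_1(v_2)\,\alpha_2(v_3)\,\alpha_3(v_1)}{\alpha_1(v_3)\,\alpha_2(v_1)\,\alpha_3(v_2)}.
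\end{equation}
Consider an edge with flags $(v_1,\alpha_1)$ and $(v_2,\alpha_2)$, and let $y,y'$ be the vectors at the opposite corners of the two adjacent triangles. Up to inversion, the two coordinates of this edge are
\begin{equation} \label{eq:edge}
-\frac{\alpha_i(y)\det(v_1,v_2,y')}{\alpha_i(y')\det(v_1,v_2,y)}\qquad(i=1,2).
\end{equation}
If all the coordinates of one triangulation are positive, then so are those of every other triangulation, and of every other cluster chart.

Let $\Sigma_0$ be the sphere with ten punctures, viewed as two ideal decagons glued along their sides. Indices are taken modulo $10$, and side $i$ joins punctures $i$ and $i+1$.

\begin{construction} \label{con:double}
Draw $\Hc_{102}$ in the first decagon, with $d_i$ boundary edges ending on side $i$. Draw its mirror image in the second decagon, with black and white exchanged. Delete the boundary vertices and join corresponding boundary edges. Call the resulting connected web $\widehat\W_0$.
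\end{construction}

Two consecutive boundary edges on one side of a honeycomb are joined by a path with three internal vertices. So every face of $\widehat\W_0$ which contains no puncture is a hexagon, and $\widehat\W_0$ is irreducible. Note also that every $d_i$ in~\eqref{eq:degrees} is divisible by $3$. Hence, even over $\CC$, the trace of $\widehat\W_0$ depends only on the underlying $\PGL_3$-local system, as the duality conjecture requires.

\begin{prop} \label{prop:sphere}
The trace of $\widehat\W_0$ takes both signs on the higher Teichm\"uller space of $\Sigma_0$.
\end{prop}
\begin{proof}
Call ten flags $(v_i,\alpha_i)$ \dfn{admissible} if $v=(v_1,\ldots,v_{10})$ is a positive matrix and $\alpha_i(v_j)>0$ for all $j\neq i$. Put $\beta_i\coloneqq\det(v_i,v_{i+1},\,\cdot\,)$, so that $\beta_i(v_j)>0$ for $j\neq i,i+1$. Every positive matrix extends to admissible flags, by taking $\alpha_i=\beta_{i-1}+\beta_i$. For admissible flags,
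\begin{equation} \label{eq:basis}
\det(\alpha_{i+1},\alpha_i,\beta_i)=\alpha_{i+1}(v_i)\,\alpha_i(v_{i+1})>0.
\end{equation}

Fix admissible flags $(v'_i,\alpha'_i)$ for the second decagon, such that
\[ C\coloneqq[\W_0](\alpha'_2,\ldots,\alpha'_{10},\alpha'_1)\neq0. \]
Here covectors are regarded as columns using the dual basis. This is possible because $[\W_0]$ is a nonzero polynomial, and any small change of the $\alpha'_i$ can be matched by a small change of the $v'_i$ which keeps the flags admissible.

Let $(v_i,\alpha_i)$ be any admissible flags for the first decagon, and let $T>0$. Define the transport $g_i$ across side $i$, from the second decagon to the first, by
\[ \alpha_{i+1}\circ g_i=\gamma_iT^2\,\alpha'_{i+1},\qquad \alpha_i\circ g_i=\gamma_iT^{-1}\alpha'_i,\qquad \beta_i\circ g_i=-\gamma_iT^{-1}\beta'_i. \]
The real number $\gamma_i$ is chosen so that $\det g_i=1$. It does not depend on $T$, and it is negative by~\eqref{eq:basis}. The map $g_i$ sends flags $i$ and $i+1$ of the second decagon to those of the first. So we have defined a framed local system on $\Sigma_0$.

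Triangulate both decagons. Admissibility shows that~\eqref{eq:triple} is positive for every triangle, and that~\eqref{eq:edge} is positive for every diagonal. For side $i$ we have $y=v_j$ and $y'=g_iv'_l$ with $j,l\neq i,i+1$. The ratios $\beta_i/\alpha_i$ and $\beta_i/\alpha_{i+1}$ are positive at $y$ and negative at $y'$, so~\eqref{eq:edge} is positive here too. Thus our local system lies in higher Teichm\"uller space.

As $T\to\infty$, the map $T^{-2}g_i$ tends to the rank one map
\[ y\longmapsto\frac{\gamma_i}{\alpha_{i+1}(v_i)}\,\alpha'_{i+1}(y)\,v_i. \]
So in the limit the two halves of the web decouple:
\[ \lim_{T\to\infty}T^{-612}\,\Tr\widehat\W_0=\pm\,C\,\prod_{i=1}^{10}\Bigl(\frac{\gamma_i}{\alpha_{i+1}(v_i)}\Bigr)^{d_i}\cdot[\W_0](v). \]
The sign $\pm$ depends only on conventions, and the product is positive because $\sum_id_i=306$ is even. By the proof of Theorem~\ref{thm:main}, we can choose $v$ so that $[\W_0](v)$ has either sign.
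\end{proof}

To pass to other surfaces we use convex projective structures. Call an element of $\SL_3(\RR)$ \dfn{hyperbolic} if it has three distinct positive eigenvalues. We need the following facts about compact oriented surfaces of negative Euler characteristic, where punctures are thought of as boundary circles.

\begin{enumerate}
\item[(G1)] The representations from higher Teichm\"uller space which are hyperbolic on all boundary circles are exactly the holonomies of convex projective structures with principal geodesic boundary~\cite{CG,FG07}.
\item[(G2)] Such structures exist with any prescribed hyperbolic conjugacy classes on the boundary circles~\cite{Gol}.
\item[(G3)] Two such structures can be glued along boundary circles with matching holonomy, and the result is again convex~\cite{Gol}.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:surface}]
View $\Sigma$ as a sphere with $g$ handles and $p$ punctures. Divide these $g+p$ objects into ten nonempty groups, and surround the groups by disjoint circles. This cuts $\Sigma$ into a copy of $\Sigma_0$ and ten other pieces. Each of these is a once-punctured disk or has negative Euler characteristic. In particular none is a disk, so $\widehat\W_0$ is still irreducible on $\Sigma$.

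Take two points of the higher Teichm\"uller space of $\Sigma_0$ at which the trace has opposite signs. The eigenvalue ratios of the holonomy around a puncture are nonconstant monomials in the coordinates~\cite{FG07}. So after a small perturbation, all ten boundary holonomies are hyperbolic at both points. By (G1)--(G3), both representations extend to representations from the higher Teichm\"uller space of $\Sigma$. The trace of $\widehat\W_0$ depends only on the restriction to $\Sigma_0$, so it takes both signs. The statement about Laurent expansions follows because all cluster coordinates are positive at these two points.
\end{proof}

\section{Future directions} \label{sec:future}

We end with some questions that our method does not answer.

\subsection{The remaining cases}

Theorem~\ref{thm:main} says nothing about $\Gr(3,n)$ for $n\leq9$. We expect that no web changes sign there. In our construction, nine columns correspond to the tame quiver $\widetilde E_6$, and it is the tenth which makes the quiver wild. Theorem~\ref{thm:surface} leaves out the finitely many surfaces with $g+p\leq9$. That bound is an artifact of doubling a decagon, and we do not expect it to be sharp. Is there an irreducible web which changes sign on the once-punctured torus?

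\subsection{Which webs are positive?}

We have not tried to minimize the size of our example. What is the least $r$ for which $[\Hc_r]$ changes sign? More generally, the proof of Proposition~\ref{prop:product} writes the invariant of the web of any Kreweras word as a product of $R$-matrices. Promotion rotates this web~\cite{HR}, and cyclically shifting the columns preserves positive matrices. So whether the invariant changes sign depends only on the promotion orbit of the word. It would be interesting to read this property off from the trip permutation.

\subsection{A positive replacement}

For $\SL_2$, the multicurve basis is turned into the theta basis by modifying parallel loops~\cite{MQ}. Our results show that for $\SL_3$ one has to modify connected webs too, already in a disk. Moreover, theta functions are positive on positive matrices, so the expansion of $[\W_0]$ in the theta basis has coefficients of both signs. Can the necessary corrections be described by diagrams?

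\end{document}
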